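# Quasi-Polynomial Monotone Circuits for Disjoint Paths and Graph Minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Containing $k$ disjoint paths between prescribed terminals and containing a fixed minor are monotone properties of undirected graphs. Robertson and Seymour showed that both can be decided in polynomial time. Some monotone properties with polynomial-time algorithms, such as having a perfect matching, require monotone circuits of exponential size. We prove that this does not happen for the problems of Robertson and Seymour. For every fixed $k$ and $H$, monotone circuits of size $n^{O(\log n)}$ decide the $k$-Disjoint Paths problem and the containment of $H$ as a minor, a topological minor, or an immersion. The same bound holds for the complement of every minor-closed class. The circuits run a local consistency test. Our main theorem states that this test solves $k$-Disjoint Paths on all graphs when it examines $O(\log n)$ vertices at a time.

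## 1 Introduction

A basic question in circuit complexity is which monotone functions need negation in order to be computed efficiently. Reachability does not need it. On the other hand, Razborov [18] proved that monotone circuits for perfect matching have superpolynomial size, and Tardos [25] found a monotone function in P whose monotone complexity is exponential. Cavalar, Göös, Riazanov, Sofronova, and Sokolov [6] recently raised the bound for matching to $2^{n^{1/3-o(1)}}$. Their bound also holds for the property that every connected component has an even number of vertices. Thus even very simple connectivity properties can be exponentially hard for monotone circuits.

**The problem.** In the $k$-Disjoint Paths problem, we are given an undirected graph and $k$ pairs of terminals, and we ask whether the pairs can be joined by vertex-disjoint paths. For $k=1$ this is reachability. For every fixed $k$, Robertson and Seymour [21] gave a polynomial-time algorithm. Such an algorithm yields polynomial-time tests for a fixed minor and, by [23], for every minor-closed class.

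Disjoint paths and minors survive the addition of edges, but the algorithms that find them are not monotone. They delete a vertex from a planar-like region of the graph, and such a region is recognized by the *absence* of edges. Dynamic programming over vertex subsets gives monotone circuits of size $2^{O(n)}$, and we know of no published bound of the form $2^{n^{o(1)}}$.

> Do disjoint paths and minor containment require monotone circuits of exponential size, as perfect matching does?

**Our results.** We answer this question in the negative by analyzing a simple test. Guess the lengths of the $k$ paths. List all partial placements of these paths that specify the status of at most $w$ vertices. Then repeatedly discard a placement if it contains a discarded one, or if it has size less than $w$ and cannot be extended in some required way. Accept if something survives.

**Theorem 1 (Informal).** *For every $k$, the consistency test with $w=O(\log n)$ decides $k$-Disjoint Paths on all $n$-vertex graphs.*

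The test only ever checks that edges are present, which leads to our second theorem.

**Theorem 2 (Informal).** *For fixed $k$ and $H$, there are monotone circuits of size $n^{O(\log n)}$ for $k$-Disjoint Paths and for containing $H$ as a minor, a topological minor, or an immersion. The same is true for the complement of every minor-closed class.*

**Related work.** The algorithm of [21] runs in cubic time, and Korhonen, Pilipczuk, and Stamoulis [14] obtained almost-linear time. Both algorithms delete irrelevant vertices.

The closest earlier work is that of Kolaitis and Vardi [13]. They introduced the existential pebble game and determined which fixed subgraph homeomorphism problems on *directed* graphs can be expressed in Datalog with inequality. Their classification matches the complexity dichotomy of Fortune, Hopcroft, and Wyllie [11]. Our test is their game with one additional kind of move, which asks what is placed on a given vertex. The passage from Datalog and consistency tests to monotone circuits is well known [1, 10], and so is the relation of these games to resolution width [2].

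Already for $k=2$, the test has to detect a discrete form of the Jordan curve theorem. Proofs of that theorem in weak formal systems were studied by Buss [3] and by Nguyen and Cook [16].

**Overview of the approach.** We view the surviving placements as the strategy of an opponent who claims to know a solution. Such an opponent can be forced to answer $O(\log n)$ optimization queries, for example "which is the first vertex of this path in the set $X$?". This is in the spirit of the simulation of NP queries by local search due to Buss and Krajíček [4]. The difficulty is that the opponent cannot be made to count. In particular, we cannot ask how often a path crosses a given curve.

We remove large clique minors as in [21] and apply the excluded minor structure theorem [22, 8]. Going up the decomposition, we show that whatever the opponent claims about a part behind a small separator can be realized in that part. Treating such a part through its behavior on the separator is the principle behind folios [21] and recursive understanding [12, 7].

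Within one torso, the irrelevant vertex theorem [24] lets us replace paths by arbitrary disjoint curves, provided that they are far from the vortices and from short noncontractible curves. This point of view goes back to [20].

Two new lemmas produce the curves. The first shows that any bounded number of the opponent's subpaths can be drawn without crossings. We express the failure of this statement by a polynomial of bounded degree over $\mathbb F_2$ and follow one of its monomials while the subpaths are cut into pieces. The second shows that, as long as we see no crossing, we can find balanced cuts that the opponent crosses only a bounded number of times. It lets us pass from a bounded number of subpaths to all of them.

**Organization of the paper.** Section 2 contains definitions and the results that we cite. Section 3 develops basic properties of strategies. Theorem 1 is proved in Section 4 and Theorem 2 in Section 5. Section 6 has further remarks and questions.

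## 2 Preliminaries

**Graphs.** Input graphs are simple and undirected, with vertex set $V$ and $n=|V|\ge 2$. Logarithms are binary. For $C\subseteq V$, the set $N(C)$ consists of the vertices outside $C$ that have a neighbor in $C$. We identify components with their vertex sets. Given distinct *terminals* $s_1,t_1,\dots,s_k,t_k$, a *linkage* is a family of pairwise disjoint paths, the $i$-th of which joins $s_i$ to $t_i$.

A *separation* is a pair $(L,R)$ with $L\cup R=V$ and no edge between $L\setminus R$ and $R\setminus L$. Its order is $|L\cap R|$. The *torso* of a bag of a tree decomposition is the subgraph induced by the bag, with its intersection with each neighboring bag made a clique.

**Circuits.** A *monotone circuit* has AND and OR gates, constants, and one input for each possible edge. Its size is its number of wires.

**Surfaces.** We refer to [15] for background. Surfaces are compact, and they may be disconnected and have boundary. The Euler genus is summed over the components after capping the boundary circles. Curves are piecewise linear. We use the weak Hanani–Tutte theorem on surfaces.

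**Proposition 1** ([5], [17, Theorem 3.2]). *Suppose that a graph is drawn in a connected closed surface so that every two edges cross an even number of times. Then it has an embedding in that surface with the same embedding scheme. In particular, the cyclic order of the edges at each vertex is preserved, with respect to a fixed orientation if the surface is orientable.*

**Graph minors.** We need three results of graph minors theory.

**Proposition 2** ([21, (5.4)]). *Let $Z\subseteq V(G)$, and let $G$ have a clique minor with at least $3|Z|/2$ branch sets. Suppose that no separation $(L,R)$ of order less than $|Z|$ has $Z\subseteq L$ and a branch set inside $R\setminus L$. Then for every partition of $Z$ there are pairwise disjoint connected subgraphs of $G$ whose intersections with $Z$ are the parts.*

**Proposition 3** ([24, (3.1)]). *For every $p$ there is $\lambda$ with the following property. Let $G=G_1\cup G_2$, where $G_1$ is embedded in a closed disc with $V(G_1\cap G_2)$ on the boundary. Let $v$ lie strictly inside each of $\lambda$ disjoint cycles of $G_1$. If $G$ has at most $p$ disjoint paths with ends in $V(G_2)$, then $G-v$ has disjoint paths joining the same pairs.*

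A graph $T$ is *$h$-almost embeddable with apex set $Z_0$* if $|Z_0|\le h$ and $T-Z_0$ is the edge-disjoint union of a graph $\Gamma_0$ and at most $h$ pairwise vertex-disjoint graphs, called *vortices*, such that:

- $\Gamma_0$ is embedded in a surface of Euler genus at most $h$ that has one hole for each vortex;
- $\Gamma_0$ meets the boundary of a hole exactly in the vertices $u_1,\dots,u_m$ that it shares with the vortex, in this order;
- the vortex has a path decomposition $(B_1,\dots,B_m)$ with $u_j\in B_j$ and $|B_j|\le h$ for all $j$.

**Proposition 4** ([8, Theorem 4], building on [22]). *For every $t\ge5$ there is $h$ with the following property. Let $G$ be $K_t$-minor-free and let $Z$ be a set of at most $t$ vertices. Then $G$ has a rooted tree decomposition with bags $U_x$ such that, for every node $x$:*

- *the torso of $U_x$ is $h$-almost embeddable with an apex set $Z_x$;*
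- *$Z_x$ contains $Z$ if $x$ is the root, and otherwise it contains the intersection of $U_x$ with the parent bag;*
- *for every child $y$ of $x$, the set $(U_x\cap U_y)\setminus Z_x$ has at most three vertices or lies in one bag of a vortex.*

**Strategies.** A *template* is a disjoint union $A$ of $k$ paths $A_1,\dots,A_k$, each of positive length, with at most $n$ vertices in total. Its vertices are called *labels*. They are integers, consecutive along each path. A *fact* is a pair $(a,v)$, where $v\in V$ and $a$ is a label or the symbol $\bot$, meaning "unused". A *position* is a set of facts such that:

1. every vertex and every label occurs in at most one fact;
2. the first label of $A_i$ occurs only with $s_i$, and the last only with $t_i$;
3. if two adjacent labels occur, then their vertices are adjacent in $G$.

**Definition 1.** A *$w$-strategy* for $A$ in $G$ is a nonempty family $\mathcal S$ of positions of size at most $w$ that is closed under subsets and has the following property. For every $\alpha\in\mathcal S$ with $|\alpha|<w$ and every label or vertex, there is a fact $f$ involving it such that $\alpha\cup\{f\}\in\mathcal S$.

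## 3 Properties of strategies

In Sections 3 and 4 we fix a template $A$ and a $w$-strategy $\mathcal S$ with $w\ge c\log n$. A position is *small* if it belongs to $\mathcal S$ and has size at most $w/2$.

Our arguments maintain a *current position* $\alpha\in\mathcal S$ and add facts to it while staying in $\mathcal S$. In particular, we can *place* a label $a$ on some vertex $\alpha(a)$, and we can *fill* a vertex with a label or with $\bot$. We always start with $O(1)$ facts and add $O(\log n)$ facts in total. All hidden constants depend only on $k$. The constant $c$ is chosen last, so that every current position is small and leaves room for the $O(1)$ facts of any temporary extension.

A set $\beta$ of facts is *compatible* with $\alpha$ if $\alpha\cup\beta\in\mathcal S$. Closure under subsets gives the following.

**Observation 1.** *A set of facts that is incompatible with the current position is incompatible with all later positions.*

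The *domain* of a label $a$ is the set of vertices $v$ such that $\{(a,v)\}$ is compatible with $\alpha$. Domains are nonempty and can only shrink.

A *segment* is a subpath $I=[i,j]$ of $A$ whose ends are placed. Its length is $|I|=j-i$. A path of $G$ *joins the ends* of $I$ if it joins $\alpha(i)$ to $\alpha(j)$. We use two kinds of segments.

- An *$X$-segment*, for $X\subseteq V$, has positive length, its ends are placed in $X$, and the domains of its inner labels avoid $X$.
- A *passage through $C$*, for $C\subseteq V$, has length at least two, its ends are placed in $N(C)$, and the domains of its inner labels lie in $C$.

Both properties persist when facts are added.

**Lemma 1.** *The following statements hold.*

(a) *Let $e$ be an edge of a segment whose ends are placed in $X$. After adding at most two facts, $e$ lies in an $X$-segment.*

(b) *If $X\subseteq X'$, then an $X'$-segment that shares an edge with an $X$-segment is contained in it.*

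(c) *If a subpath of $A$ has a placed label and all its domains lie in $W\subseteq V$, then they lie in one component of $G[W]$. In particular, an $X$-segment with a placed inner label is a passage through a component of $G-X$.*

*Proof.* For (a), take the last label before $e$ whose domain meets $X$ and place it in $X$. Then do the same with the first such label after $e$. For (b), the ends of the $X$-segment cannot be inner labels of the $X'$-segment. For (c), let $a,a'$ be adjacent labels. Every vertex $v$ in the domain of $a$ has a neighbor in the domain of $a'$, as we see by temporarily adding $(a,v)$ and placing $a'$. Now use induction on the distance from the placed label. ∎

We refer to (a) as *locating* the $X$-segment of $e$.

**Definition 2.** A set $C\subseteq V$ is *sound* if, at every small position, the passages through $C$ can be *routed*: there are paths of $G$ joining their ends whose interiors are pairwise disjoint and lie in $C$.

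There are at most $|N(C)|$ passages through $C$, because their first labels are distinct. If $N(C)$ is a clique, then $C$ is sound, since single edges give a routing.

**Lemma 2.** *Let $|N(C)|=O(1)$, and let $\mathcal P$ be a set of passages through $C$ at a small position $\alpha$. Then there is a position $\beta$, compatible with $\alpha$ and of size at most $|N(C)|+|\mathcal P|$, at which all members of $\mathcal P$ are passages through $C$.*

*Proof.* Fill $N(C)$ and place the second label of each member of $\mathcal P$. Let $\beta$ consist of the facts about these vertices and labels. No inner label of a member of $\mathcal P$ is placed in $N(C)$, and $\beta$ fills all of $N(C)$. So every member is an $N(C)$-segment at $\beta$ whose second label is placed in $C$. Since $C$ is a union of components of $G-N(C)$, Lemma 1(c) applies. ∎

Hence it suffices to verify soundness at positions of size at most $2|N(C)|$. For this reason, the facts used at different nodes of a tree decomposition do not accumulate.

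## 4 Logarithmic consistency decides disjoint paths

We now give the formal version of the first theorem.

**Theorem 1.** *For every $k\ge1$ there is $c$ such that the following holds. Let $G$ be an $n$-vertex graph with $k$ pairs of terminals, and let $w\ge c\log n$. Then $G$ has a linkage if and only if some template has a $w$-strategy in $G$.*

A linkage defines a template and a position that fills every vertex. The subsets of size at most $w$ of this position form a strategy. The rest of the section proves the converse.

### 4.1 Reduction to one torso

**Lemma 3.** *If $G$ has no linkage, then we can add edges to $G$, without creating a linkage, so that the following holds. There is a set $V'$ containing the terminals such that $G[V']$ is $K_{5k}$-minor-free, and the neighborhood of every component of $G-V'$ is a clique of size at most $2k$.*

*Proof.* Start with $V'=V$. We maintain the condition on the components and the condition that $G[V']$ has no linkage.

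Suppose that $G[V']$ has a $K_{5k}$-minor. Among the separations $(L,R)$ of $G[V']$ with all terminals in $L$ and some branch set in $R\setminus L$, take one of minimum order, and let $Z=L\cap R$. The pair formed by the set of terminals and $V'$ is a candidate, so $|Z|\le2k$. At least $3k$ branch sets avoid $Z$, and they all lie in $R\setminus L$. By minimality, Proposition 2 applies to $G[R]$ and $Z$.

Make $Z$ a clique and replace $V'$ by the smaller set $L$. Suppose that the new graph $G[L]$ has a linkage, and choose its paths to be induced. Its edges inside $Z$ then form a matching. Proposition 2 replaces these edges by disjoint paths in the old graph $G[R]$ that avoid the rest of $Z$. This gives a linkage in the old graph $G[V']$, a contradiction.

An old component with a neighbor in $R\setminus L$ has all its neighbors in $R$, because they form a clique. Hence every new component has its neighborhood in $Z$.

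When the process stops, $G$ has no linkage, because an induced path with both ends in $V'$ stays in $V'$. ∎

The main work lies in the next lemma, where $h$ depends only on $k$.

**Lemma 4.** *Let $C,U\subseteq V$. Let $T\supseteq G[U]$ be a graph on $U$ that is $h$-almost embeddable with an apex set $Z_0\supseteq N(C)$. Suppose that every component $K$ of $G[C\setminus U]$ is sound, that $N(K)$ is a clique of $T$ of size at most $h$, and that one of the following holds:*

(i) *$N(K)$ is a clique of $G$;*

(ii) *$|N(K)\setminus Z_0|\le3$;*

(iii) *$N(K)\setminus Z_0$ lies in one bag of a vortex.*

*Then $C$ is sound.*

*Proof of Theorem 1 from Lemma 4.* Suppose that $G$ has a strategy but no linkage. Adding edges preserves strategies, so we may assume that $G$ and $V'$ are as in Lemma 3. Call the components of $G-V'$ *outer*. Apply Proposition 4 to $G[V']$ and the set of terminals, taking $h\ge2k$.

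For the root $x$, let $S_x$ be the set of terminals and let $C_x=V\setminus S_x$. For any other node $x$, let $S_x$ be the intersection of $U_x$ with the parent bag. Let $C_x$ consist of the vertices outside $S_x$ in the bags of the subtree at $x$, together with the outer components adjacent to these vertices. Outer components have cliques as neighborhoods, so $N(C_x)\subseteq S_x\subseteq Z_x$ in both cases.

We show, from the leaves up, that every union $C$ of components of $G[C_x]$ is sound. A component $K$ of $G[C\setminus U_x]$ is a component of $G-U_x$. If $K$ avoids $V'$, then it is outer, so it is sound and satisfies (i). Otherwise, $K$ is a component of $G[C_y]$ for a child $y$ of $x$. Then $K$ is sound by induction, and $N(K)\subseteq S_y$ gives (ii) or (iii). So Lemma 4 applies to $C$ and the torso of $U_x$.

Finally, place the ends of $A_1,\dots,A_k$. Each $A_i$ now either is a single edge, whose ends are adjacent in $G$, or is a passage through the set of nonterminals. This set is sound, so we obtain a linkage, a contradiction. ∎

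### 4.2 Apices and deep vertices

From now on we work in the setting of Lemma 4. By Lemma 2, we may start at a position of size at most $2h$. Let $\mathcal P$ be the set of its passages through $C$. We have to route $\mathcal P$.

A *step* is a $U$-segment inside a member of $\mathcal P$ that has length one or is a passage through a component of $G-U$. By Lemma 1, three facts suffice to locate the step of a given edge.

**Removing the apices.** Fill $Z_0$ and locate all steps with an end in $Z_0$. Call the components through which these steps pass *special*. For each special $K$, fill $N(K)$ and place the successors of the labels found there.

A step is *special* if it has an end in $Z_0$ or passes through a special component. From the members of $\mathcal P$, delete the edges and inner labels of the special steps, as well as the labels placed in $Z_0$. What remains is a family $\mathcal L$ of $O(1)$ pairwise disjoint segments, possibly of length zero. Let $Z_1$ be the set of vertices that carry their ends.

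Let $C'$ be obtained from $C$ by removing $Z_0$ and the special components. We claim that all domains of labels of $\mathcal L$ lie in $C'$. They avoid $Z_0$ because $Z_0$ is filled. Suppose that a label $a$ of $\mathcal L$ could be placed in a special component $K$. Then $a$ is an inner label of an $(N(K)\cup Z_0)$-segment. Applying Lemma 1(c) after this temporary placement shows that the segment starts in $N(K)$, and that its second label, which is therefore already placed, lies in $K$. So the segment is a special step, a contradiction.

Special steps can be routed, because they are edges of $G$ or passages through sound components. It therefore suffices to find a *linkage for $\mathcal L$* in $G[C']$, that is, disjoint paths joining the ends of its members.

**Simplifying the graph.** A nonspecial component $K$ of $G[C\setminus U]$ is *narrow* if it satisfies (i) or (ii), and *wide* otherwise. Let $G^\circ$ be obtained from $G[C']$ by deleting each narrow $K$ and making $N(K)\setminus Z_0$ a clique.

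A linkage for $\mathcal L$ in $G^\circ$ gives one in $G[C']$. Indeed, choose its paths to be induced. Each of their edges that is not in $G$ comes from a narrow component satisfying (ii). A clique on at most three vertices contains at most one edge of the linkage. So these edges can be replaced by paths through distinct components.

Let $\Gamma$ be the spanning subgraph of the embedded part of $T-Z_0$ formed by the edges of $G^\circ$. A *cell* is an edge of $G^\circ$ that belongs to a vortex, or a graph $G[K\cup(N(K)\setminus Z_0)]$ with $K$ wide. The vertices of a cell that lie in $U$ are its *attachments*. They lie in one bag of a vortex.

From here on, all steps and segments lie inside members of $\mathcal L$. A step through a wide component *uses* the cell of that component. Every other step uses the edge of $G^\circ$ between its ends, which is a cell or an edge of $\Gamma$.

**Simplifying the surface.** For every vertex of $Z_1$ that is not in a vortex, cut a small hole touching it, and let the vertex be a vortex by itself. Take a thin neighborhood of the union of $\Gamma$ and the boundaries of the holes, and cap its new boundary circles with discs. This does not increase the Euler genus.

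Discard the components of this surface that have no hole. Their vertices are not connected to $Z_1$ in $G[C']$, so by Lemma 1(c) they lie in no domain of a label of $\mathcal L$. We obtain a surface $\Sigma$ of Euler genus at most $h$ with $b=O(1)$ holes. Every component has a hole, and every face is a disc.

**Deep vertices.** Let $R$ be the radial graph. It has a node for each vertex of $\Gamma$ and each face, and an edge for each corner of a face. It is drawn in $\Sigma$. Take $\lambda$ from Proposition 3 for $p=|\mathcal L|$, and let $\rho=2(\lambda+1)$.

Let $\mathcal C$ be a maximal family of pairwise disjoint cycles of $R$ that have length at most $2\rho$, avoid the boundary of $\Sigma$, and do not bound a disc in $\Sigma$. Let $Q$ be the set of vertices of $\Gamma$ that lie on the boundary of $\Sigma$ or on a cycle of $\mathcal C$. Let $X$ consist of all vertices of the vortices and all vertices of $\Gamma$ at distance at most $\rho$ from $Q$ in $R$. The vertices of $Y=V(\Gamma)\setminus X$ are *deep*. Note that $Z_1\subseteq X$.

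**Lemma 5.** *Every deep vertex $v$ lies in the interior of $\lambda+1$ nested discs that avoid the boundary of $\Sigma$ and are bounded by disjoint cycles of $\Gamma$.*

*Proof.* The ball of radius $\rho$ around $v$ in $R$ avoids $Q$. Since $\rho$ is even, it also avoids the face nodes on the cycles of $\mathcal C$. The fundamental cycles of a breadth-first tree of this ball have length at most $2\rho$, so they bound discs by the maximality of $\mathcal C$. Hence every closed walk in the ball is contractible.

For $1\le i\le\lambda+1$, let $\Omega_i$ be the union of the closed faces at distance at most $2i-1$ from $v$. It is connected and avoids the boundary of $\Sigma$. Every closed curve in $\Omega_{\lambda+1}$ is homotopic to a closed walk in the ball. So each boundary circle of a thin neighborhood of $\Omega_{\lambda+1}$ is contractible, and thus bounds a disc [9, Theorem 1.7]. One of these discs contains $\Omega_{\lambda+1}$, since otherwise $\Sigma$ would have a component without boundary.

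Inside this disc, the frontier of $\Omega_i$ is a subgraph of $\Gamma$ that separates $v$ from the boundary of the disc. It therefore contains a cycle surrounding $v$. These cycles are disjoint because $\Omega_i$ lies in the interior of $\Omega_{i+1}$. ∎

### 4.3 Links and plans

Thicken $\Gamma$ slightly, replacing its vertices by discs and its edges by bands. Let $D$ be the union of all bands and the discs of the deep vertices.

A *port* is a pair $(u,e)$, where $u\in X$ and $e$ is an edge of $\Gamma$ at $u$. We identify it with the interval of $\partial D$ in which the band of $e$ meets the disc of $u$. A *chord* is a pair of ports at distinct vertices, and we also view it as an edge between these vertices. A set of chords is *drawable* if they can be represented by pairwise disjoint curves in $D$ that join the midpoints of their ports and otherwise avoid $\partial D$.

A *slot* is a port or a cell. A port $(u,e)$ is *incident* with $u$, and a cell is incident with its attachments.

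A *link* is an $X$-segment whose first and last steps have been located. Either it is a single step that uses a cell, or its first and last steps use edges of $\Gamma$. In the latter case they determine two ports, which form the *chord of the link*. These ports lie in the same component of $D$. This follows from Lemma 1(c), since two deep vertices in one component of $G[C'\setminus X]$ lie in one component of $\Gamma[Y]$.

**Events.** A *half-edge* is a pair $(a,e)$ consisting of a label and an incident edge of a member of $\mathcal L$. Half-edges are linearly ordered along each member. An *event* is a pair consisting of a half-edge $(a,e)$ and a slot. It *holds* if $a$ is placed in $X$, the edge $e$ lies in a step, and the slot is the cell used by this step or the port at $\alpha(a)$ of the edge used by it.

If $a$ is placed in $X$, then locating the step of $e$ makes exactly one event on $(a,e)$ hold. A cell occurs in at most $2h$ events that hold. A port occurs in at most one, because the two steps at a label lead to different vertices. In particular, distinct links have no common port.

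An event is *possible* if it holds at some position of size at most $h+1$ that is compatible with the current one. Several events are *jointly possible* if such positions can be chosen with a compatible union. Thus $O(1)$ jointly possible events can be made to hold by adding $O(1)$ facts. Conversely, Lemma 2, applied to one step after another, shows that $O(1)$ events that hold are jointly possible. By Observation 1, events that are not jointly possible never hold together later.

A segment is *confined* to a set $S$ of slots if all possible events on its half-edges have their slots in $S$.

**Definition 3.** A *task* is a triple $(\mathcal I,Z,S)$, where $Z\subseteq X$, $S$ is a set of slots, and $\mathcal I$ is a set of $Z$-segments confined to $S$. A *plan* for the task consists of one path for each member of $\mathcal I$, joining its ends, such that:

- every edge of these paths belongs to a cell of $S$ or is a chord with both ports in $S$;
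- no two of these chords have a common port;
- the interiors of the paths are pairwise disjoint and avoid $Z$.

The plan is *drawable* if its set of chords is drawable.

The *initial task* consists of the members of $\mathcal L$ of positive length, the set $Z_1$, and the set of all slots.

**Lemma 6.** *If the initial task has a drawable plan, then $G^\circ$ has a linkage for $\mathcal L$.*

*Proof.* Draw the chords. If a component of $D$ is a single band, replace the curve in it by the edge of that band. Put the other curves in general position with respect to $\Gamma$, and add them to $G^\circ$, turning their ends and their crossings with $\Gamma$ into vertices. The resulting graph $G^*$ consists of a subdivision of $G^\circ$ and some new edges. The plan gives a linkage for $\mathcal L$ in $G^*$.

After further subdivision, each new edge lies in the union of the disc of a deep vertex $v$ and the bands at $v$. The thickening is thin, so this union lies strictly inside all but the innermost of the cycles given by Lemma 5 for $v$. The discs of these cycles contain no vertex of a vortex, and so no vertex of $Z_1$. By Proposition 3, we can subdivide a new edge and delete the subdividing vertex while keeping a linkage. This does not affect any of the cycles. Doing so for all new edges leaves a linkage in a subdivision of $G^\circ$. ∎

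It remains to find a drawable plan for the initial task. We first explain how to divide a task.

Let $S$ be a set of slots. A *label switch* of $S$ is a label whose two half-edges carry events that hold, exactly one of them with its slot in $S$. A *link switch* of $S$ is a link whose chord has exactly one port in $S$.

**Lemma 7.** *Suppose that two events hold on half-edges $\eta<\eta'$ of one segment, and exactly one of them has its slot in $S$. After adding $O(1)$ facts, there is a switch of $S$ whose half-edges all lie between $\eta$ and $\eta'$, inclusive.*

*Proof.* By symmetry between $S$ and its complement, assume that the slot at $\eta$ is in $S$. Take the earliest possible event after $\eta$ whose slot is not in $S$, and make it hold. Let $(a,e)$ be its half-edge.

If $e$ follows $a$, make the event on the other half-edge of $a$ hold. Its slot is in $S$ by our choice, so $a$ is a label switch.

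If $e$ precedes $a$, locate the link of $e$. Its first half-edge is not earlier than $\eta$, so the slot there is in $S$. A link that uses a cell has the same slot at both ends. Hence this link has a chord and is a link switch. ∎

To *split* a task $(\mathcal I,Z,S)$ along a partition $S_1,\dots,S_q$ of $S$, proceed as follows.

1. Let $Z'$ consist of $Z$ and all vertices incident with slots of two different parts. Fill $Z'\setminus Z$, and cut the members of $\mathcal I$ at the labels placed in $Z'$.
2. For each resulting segment, make the event on its first half-edge hold. If the segment is still not confined to one part, make an event in another part hold and apply Lemma 7. Inner labels avoid $Z'$, so we find a link with ports in different parts. Call it a *bridge*.
3. Remove the bridge from its segment and add the vertices at its ends to $Z'$. Repeat from item 2 with the remaining subsegments of positive length.

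In the end every segment is confined to one part, and we have tasks $(\mathcal I_i,Z',S_i)$ for $1\le i\le q$. The procedure adds $O(|\mathcal I|+|Z'\setminus Z|)$ facts.

**Lemma 8.** *Suppose that each task $(\mathcal I_i,Z',S_i)$ has a plan that uses no port of a bridge. Then these plans and the chords of the bridges form a plan for $(\mathcal I,Z,S)$.*

*Proof.* A vertex shared by two of the plans is incident with slots of two parts. It thus belongs to $Z'$ and is not an inner vertex of any path. Now concatenate the paths and chords along each member of $\mathcal I$. The vertices at which they are joined are distinct, because they carry distinct labels. They avoid $Z$, because the members of $\mathcal I$ are $Z$-segments. ∎

### 4.4 Drawing a bounded number of links

**Lemma 9.** *Let $F$ be a set of $m=O(1)$ links that have chords. Then the set of their chords is drawable.*

*Proof.* We may treat the components of $D$ separately, so assume that all the chords lie in one component $D_0$. If $D_0$ is a single band, there is nothing to prove. Otherwise, list its deep vertices as $y_1,\dots,y_\nu$ so that each $y_t$ with $t>1$ has an earlier neighbor in $\Gamma$, called its *parent*. Let $X_t=X\cup\{y_1,\dots,y_t\}$.

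**An order on the ends of edges.** Let $\Delta\subseteq D_0$ be the union of:

- a thin collar of $\partial D_0$;
- a very small disc around each $y_t$;
- for each $t>1$, a thin strip from the disc of $y_t$ to the disc of its parent, running beside the edge between them;
- a thin strip from the disc of $y_1$ to the collar.

The strips are disjoint and avoid $\Gamma$. We have attached a thickened tree to a collar, so $\Delta$ is again a collar of $\partial D_0$. Let $D'$ be the closure of $D_0\setminus\Delta$. Every edge of $\Gamma$ that meets $D_0$ meets $D'$ in one curve, and these curves are disjoint. Their ends are called *darts*. Thus there is one dart for each end of such an edge.

Order each boundary circle of $D'$ linearly, starting away from the tree and the darts. The darts at $y_t$ and at its descendants form an interval. Hence:

$$\text{no dart at a vertex of } X_{t-1} \text{ lies between two darts at } y_t. \tag{1}$$

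**A polynomial.** A *$t$-segment* is an $X_t$-segment inside a member of $F$ whose first and last steps have been located. These steps give it two darts, and distinct $t$-segments have distinct darts. The *color* of a $t$-segment, and of its darts, is the member of $F$ that contains it. All such darts lie on at most $2m+1$ circles. The members of $F$ are $0$-segments. The $\nu$-segments are steps, by Lemma 1(c), and distinct ones use distinct edges.

The *signature* of a set $\mathcal U$ of $t$-segments consists of the following numbers modulo 2:

- for every color $I$ and every one of these circles $O$, the number $a_{I,O}$ of darts of $\mathcal U$ of color $I$ on $O$;
- for all distinct colors $I,J$, the number $b_{I,J}$ of pairs of darts of $\mathcal U$ on a common circle such that the earlier has color $I$ and the later has color $J$.

Let $\psi(\mathcal U)=1$ if $\mathcal U$ has the same signature as $F$, and let $\psi(\mathcal U)=0$ otherwise.

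*Claim. If $\psi(\mathcal U)=1$ for a set $\mathcal U$ of $\nu$-segments, then the chords of $F$ are drawable.*

Draw each member of $\mathcal U$ along its edge in $D'$. For each circle $O$, cut the corresponding annulus of $\Delta$ at the starting point to obtain a rectangle. Its inner side carries darts of $\mathcal U$. Its outer side carries ports of $F$, in the same order as their darts. Since the numbers $a_{I,O}$ agree, each color has an even number of points on the rectangle. Join them in pairs by curves inside the rectangle.

List these points by going forward along the inner side and then backward along the outer side. Modulo 2, the number of crossings between colors $I$ and $J$ in the rectangle equals the number of pairs in which a point of color $I$ precedes a point of color $J$. We count these pairs by type.

- The pairs on the inner side give the contribution of $O$ to $b_{I,J}(\mathcal U)$.
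- The pairs with one point on each side give $a_{I,O}a_{J,O}$.
- The pairs on the outer side give $a_{I,O}a_{J,O}$ minus the contribution of $O$ to $b_{I,J}(F)$.

Summing over all circles gives $b_{I,J}(\mathcal U)+b_{I,J}(F)=0$.

Each color now forms a curve between its two ports together with some closed curves, and distinct colors cross an even number of times. Since $D_0$ is connected, we can merge each closed curve into the main curve of its color along two parallel arcs. This preserves the parities. Remove self-crossings by the smoothing that keeps the curve connected.

Shrink each boundary circle of $D_0$ to a vertex, subdivide the curves near their ends, and apply Proposition 1. Reopening the holes gives disjoint curves whose ends appear in the original cyclic orders. A homeomorphism onto $D_0$ takes these ends to the ports. This proves the claim.

Assume from now on that the chords of $F$ are not drawable. For a set $\mathcal U$ of $t$-segments, define

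$$\mu(\mathcal U)=\sum_{\mathcal V\subseteq\mathcal U}\psi(\mathcal V)\in\mathbb F_2 .$$

This function has four properties.

(M1) *Some $\mathcal U\subseteq F$ has $\mu(\mathcal U)=1$.* Indeed, $\sum_{\mathcal U\subseteq F}\mu(\mathcal U)=\psi(F)=1$.

(M2) *Every set of $\nu$-segments has $\mu=0$.* This follows from the claim.

(M3) *If $|\mathcal U|>\delta:=m(2m+1)+2m^2$, then $\mu(\mathcal U)=0$.* In the indicator variables of $\mathcal V\subseteq\mathcal U$, each $a_{I,O}$ is linear and each $b_{I,J}$ is quadratic. So $\psi$ is a multilinear polynomial of degree at most $\delta$, and $\mu(\mathcal U)$ is its coefficient of the product of all variables.

(M4) *Suppose that a label placed at $y_t$ cuts a $(t-1)$-segment $I$ into $t$-segments $I'$ and $I''$. If $\mathcal U$ is a set of other $(t-1)$-segments, then*

$$\mu(\mathcal U+I)=\mu(\mathcal U+I')+\mu(\mathcal U+I'')+\mu(\mathcal U+I'+I'').$$

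Here $+$ inside the parentheses denotes adding an element. The two new darts have the same color and lie on the same circle. By (1), we have $\psi(\mathcal V+I'+I'')=\psi(\mathcal V+I)$ for all $\mathcal V\subseteq\mathcal U$. Expanding the four sums gives the identity.

**Following a monomial.** Call $(t,\mathcal U)$ *bad* if $\mathcal U$ is a set of $t$-segments with $\mu(\mathcal U)=1$. There is a bad pair with $t=0$, by (M1), and none with $t=\nu$, by (M2). We describe a *phase* that turns any bad pair into one with larger $t$. We then show that all phases together add only $O(\log n)$ facts. So the phases can be repeated until $t=\nu$, which is a contradiction.

Let $(t,\mathcal U)$ be bad. Mark a middle edge $e_I$ of each $I\in\mathcal U$. For $q\ge t$, let $I^q$ be the $q$-segment of $e_I$, which we locate only when it is needed. Let $\mathcal U^q=\{I^q: I\in\mathcal U\}$. By Lemma 1(b), the segments $I^q$ shrink as $q$ grows.

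We maintain $t^-<t^+$ with $\mu(\mathcal U^{t^-})=1$ and $\mu(\mathcal U^{t^+})=0$, starting with $t^-=t$ and $t^+=\nu$. The two subpaths of $I^{t^-}$ on either side of $I^{t^+}$ are the *margins* of $I$. The *weight* of a margin is its length divided by $|I|$. There are at most $2\delta$ margins, and initially their weights are at most $1/2$. At all times some weight is positive, because $\mathcal U^{t^-}\neq\mathcal U^{t^+}$.

A *probe* takes a margin of maximum weight, say of $I$, and a middle edge $e$ of this margin. The labels between $e$ and $e_I$ are inner labels of $I^{t^-}$, and one of them is an end of $I^{t^+}$. Let $q$ be the least index such that one of them can be placed at $y_q$, and place it there. Then $t^-<q\le t^+$.

Locate $\mathcal U^{q-1}$ and $\mathcal U^q$. By the choice of $q$, the edge $e$ lies in $I^{q-1}$ but not in $I^q$. The value of $\mu$ drops from 1 to 0 along one of the pairs $(t^-,q-1)$, $(q-1,q)$, and $(q,t^+)$. In the first and third cases, we make that pair the new $(t^-,t^+)$ and probe again. The chosen margin has lost at least half of its length, and no margin has grown. In the second case the phase ends. Each probe adds $O(1)$ facts.

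Suppose that the phase ends with its $r$-th probe. Then $y_q$ cuts $I^{q-1}$ into $I^q$ and a $q$-segment $J$ inside the chosen margin. The other members of $\mathcal U^{q-1}$ and $\mathcal U^q$ coincide, since $y_q$ carries only one label. The maximum weight is halved by every $2\delta$ consecutive probes before the last one, so

$$1\le|J|\le 2^{-1-\lfloor (r-1)/(2\delta)\rfloor}\,|I|\le2^{-r/(2\delta)}\,|I|. \tag{2}$$

By (M4), one of the sets $\mathcal U^q-I^q+J$ and $\mathcal U^q+J$ forms a bad pair with $q$. We call the phase a *replacement* or an *addition*, respectively.

The size of $\mathcal U$ never decreases, so by (M3) there are at most $\delta$ additions. By (2), each has at most $2\delta\log n$ probes. Consider the potential $\sum_{I\in\mathcal U}\log|I|$. It is nonnegative and initially at most $\delta\log n$. An addition raises it by at most $\log n$, and by (2) a replacement with $r$ probes lowers it by at least $r/(2\delta)$. Hence there are at most $6\delta^2\log n$ probes in total. ∎

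### 4.5 Plans without crossings

Given a cyclic order of slots, two chords *cross* if their four ports are distinct and alternate. An *interval* is a possibly empty set of cyclically consecutive slots.

**Lemma 10.** *Let $(\mathcal I,Z,S)$ be a task with $|\mathcal I|=O(1)$, and let $\mathcal A$ be a set of chords. Suppose that $S$ is cyclically ordered so that, for every interval $J$, at most $d=O(1)$ vertices are incident with slots of both $J$ and $S\setminus J$. Then, after adding $O(\log n)$ facts, one of the following holds:*

(a) *the task has a plan whose chords belong to $\mathcal A$ and do not cross each other;*

(b) *a link inside a member of $\mathcal I$ has a chord that is not in $\mathcal A$;*

(c) *two links inside members of $\mathcal I$ have crossing chords.*

*Proof.* Assume that (a) fails and that (b) and (c) never occur during the following procedure.

A *state* consists of a task $(\mathcal I',Z',S')$ and a set $\mathcal B$ of links with chords. We require that $S'\subseteq S$, that the members of $\mathcal I'$ and $\mathcal B$ are pairwise edge-disjoint subsegments of members of $\mathcal I$, and that the task has no *good* plan. A plan is good if its chords belong to $\mathcal A$, do not cross each other, and neither cross nor share a port with a chord of $\mathcal B$. The given task with $\mathcal B=\emptyset$ is a state.

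Order $S'$ as in $S$. The bound $d$ also holds for the intervals of $S'$. Suppose that we split a state along a partition of $S'$ into intervals and add the bridges to $\mathcal B$. Then one of the new tasks gives a state. Otherwise, Lemma 8 would combine their good plans into a good plan of the old task, since chords inside disjoint intervals do not cross.

Fix a state. We need a split that is balanced and has few bridges.

*Claim 1. If the first and last slots of an interval $J$ of $S'$ are the ports of a link, then the members of $\mathcal I'$ contain no link switch of $J$ and at most $d$ label switches of $J$.*

A link switch would cross the given link. Distinct label switches are placed at distinct vertices, each incident with slots of both $J$ and $S'\setminus J$. This proves Claim 1.

Let $L$ and $L'$ be disjoint intervals of $S'$. An *$(L,L')$-pair* consists of two events on one member of $\mathcal I'$, one with its slot in $L$ and the other with its slot in $L'$. Its *span* is the set of half-edges between the two events, inclusive. Put $r=3d+1$. We say that $L$ and $L'$ are *joined* if $r$ such pairs with disjoint spans are jointly possible. If $L$ and $L'$ are not joined, then there will never be $r$ links inside members of $\mathcal I'$ with one port in $L$ and the other in $L'$.

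*Claim 2. If $L$ and $L'$ are joined, then after adding $O(1)$ facts some link inside a member of $\mathcal I'$ has one port in $L$ and the other in $L'$.*

Make the $r$ pairs hold, and use Lemma 7 to find a switch of $L$ in each span. At least $2d+1$ of these are link switches. Suppose that none has a port in $L'$. The set $S'\setminus(L\cup L')$ consists of two intervals, so $d+1$ of the links have a port in the same one of them, say $L''$.

These chords do not cross, so they are nested. Hence the ports of one of them bound an interval $J\subseteq L\cup L''$ that contains the ports of all of them. Each of the $d+1$ spans now contains an event in $J$ and an event in $L'$, both of which hold. Lemma 7 gives $d+1$ distinct switches of $J$, contrary to Claim 1. This proves Claim 2.

*Claim 3. Let $m_0=\max\{8h,\,20(6d+3r)\}$, and suppose that $m=|\mathcal I'|$ satisfies $m_0<m=O(1)$. After adding $O(1)$ facts, we obtain a state with at most $4m/5$ members, each contained in a member of $\mathcal I'$.*

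Make the $2m$ events at the ends of the members hold. Every slot occurs in at most $2h$ of them. So we can partition $S'$ into three consecutive intervals $L_1,L_2,L_3$, each containing the slots of at least $m/2$ of these events. Indices are taken modulo 3. A *tail* of $L_i$ is a final subinterval of $L_i$.

For $i=1,2,3$ in turn, we define an interval $J_i$. If $L_i$ and $L_{i+1}$ are not joined, let $J_i=\emptyset$. Otherwise, take the shortest tail of $L_{i+1}$ that is joined to $L_i$. Claim 2 gives a link from $L_i$ to this tail. Let $J_i\subseteq L_i\cup L_{i+1}$ be the interval from one of its ports to the other, inclusive. In both cases, the tail $L_{i+1}\setminus J_i$ is not joined to $L_i$.

The intervals $J_i$ are disjoint, because their links neither cross nor share a port. Split along the six intervals $J_i$ and $L_i\setminus(J_{i-1}\cup J_i)$. The first stage of the split cuts at no more than $6d$ labels. By Claim 1, no bridge has a port in any $J_i$. Hence every bridge runs between $L_i$ and $L_{i+1}\setminus J_i$ for some $i$, and there are fewer than $3r$ bridges.

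The split therefore creates at most $12d+6r$ new ends. Each of the six intervals avoids some $L_i$, so it contains the slots of at most $3m/2$ old ends. Every new task thus has at most $3m/4+6d+3r\le4m/5$ members. This proves Claim 3.

We now proceed in rounds. First, apply Claim 3 until the state has at most $m_0$ members. Then, in every member, locate the link of a middle edge. Cut the member at the ends of this link, keeping the link as a member, and add the vertices at these ends to $Z'$. The result is a state, since a good plan for it would be good for the previous state. It has at most $3m_0$ members. Each of them is a link or has at most half the length of the member from which it was cut.

A round adds $O(1)$ facts. After $O(\log n)$ rounds, all members are links. A link that uses a one-edge cell is routed along this edge. The links through a wide component $K$ are routed in its cell, because $K$ is sound. Every other link is represented by its own chord. This is a good plan, a contradiction. ∎

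### 4.6 Cutting the surface

Cut $\Sigma$ along the cycles of $\mathcal C$, and call the resulting components *pieces*. Every component of $D$ lies in one piece, and every hole borders one piece. Assign each port to the piece of its component of $D$, and each cell to the piece of the hole of its vortex.

**Lemma 11.** *Let $S$ be the set of slots of one piece $P$. Then every task $(\mathcal I,Z,S)$ with $|\mathcal I|=O(1)$ has a drawable plan.*

*Proof.* Let $D_P$ be the union of the components of $D$ that lie in $P$.

**Hubs.** Let $Q_P$ consist of the vertices of $\Gamma$ on the boundary of $\Sigma$ and on the cycles that border $P$. We first check that only $O(1)$ cycles border $P$.

A piece of positive Euler characteristic is a disc. Its boundary does not come from $\mathcal C$: a two-sided cycle would bound this disc, and a one-sided cycle would close it up to a component without boundary. So at most $b$ pieces are discs. The Euler characteristics of the pieces sum to $\chi(\Sigma)\ge-h-b$. A piece $P'$ with $q(P')$ boundary circles has Euler characteristic at most $2-q(P')$. Therefore

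$$\sum_{P':\,q(P')\ge3}\bigl(q(P')-2\bigr)\le h+2b. \tag{3}$$

In particular, $q(P)=O(1)$.

Every vertex with a port in $S$ is at distance at most $\rho$ from $Q_P$ in $R$. To see this, follow a shortest path from it towards $Q$ until the path first meets the boundary of $\Sigma$ or a cycle of $\mathcal C$. Such a cycle borders $P$. If the path meets it in a face node, take one more edge along the cycle.

Take a breadth-first forest of depth $\rho$ in $R$ with the vertices of $Q_P$ as roots. All its vertices from $\Gamma$ belong to $X$. Cap the holes of $\Sigma$ with discs. Form the union of these caps, the discs of the vertices of $\Gamma$ in the forest, and a thin neighborhood of the forest. This union consists of $b'=O(1)$ disjoint discs, which we call *hubs*. There is one hub for each hole and one for each root not on a hole. The hubs meet $D_P$ exactly in its ports.

Represent the slots of $S$ by points on the boundaries of the hubs. A port is represented by its midpoint. A cell with attachments in the bag $B_j$ of a vortex is represented by a point just after the tree rooted at $u_j$. We claim:

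$$\text{for every boundary arc of a hub, } O(1) \text{ vertices have slots of } S \text{ both on and off it.} \tag{4}$$

Assign to each vertex an arc that contains its slots. For a vertex outside the vortices, take the arc around its subtree, or the whole circle if it is a root. For a vertex of a vortex, take the arc covering the trees and cells of the consecutive bags that contain it. Every point lies in at most $h+\rho+1$ of these arcs. The arc of a vertex counted in (4) contains an end of the given arc. This proves (4).

**A potential.** Let $E$ be a set of disjoint curves that end on the hubs and otherwise avoid them. Let $\Lambda(E)$ be the union of the hubs and thin bands along these curves. Define

$$\varphi(E)=|E|-(\text{number of boundary circles of }\Lambda(E)).$$

Up to a homeomorphism fixing the hubs, $\Lambda(E)$ is determined by the ends of the bands and by which bands are twisted relative to fixed orientations of the hubs.

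Adding a curve raises the number of boundary circles by at most one, so it does not decrease $\varphi$. It leaves $\varphi$ unchanged only if its ends lie on one circle and its band splits that circle into two. Consequently, adding two curves whose ends alternate on one circle increases $\varphi$. We have $\varphi(E)\ge\varphi(\emptyset)=-b'$, and Euler's formula gives $\varphi(E)\le b'+h$.

Let $E_0$ be the set of arcs that remain of $\partial D_P$ when the interiors of the ports are removed. Boundary circles without ports are ignored. Let $F$ be a set of $O(1)$ links with chords inside members of $\mathcal I$. By Lemma 9, these chords have a drawing in $D_P$. We identify $F$ with the curves of a drawing, and let $\Phi(F)$ be the minimum of $\varphi(F\cup E_0)$ over all drawings.

Suppose that the task has no drawable plan. We show that, by adding $O(\log n)$ facts, we can enlarge $F$ to a set $F'$ with $\Phi(F')>\Phi(F)$, whose size is bounded in terms of $|F|$ and $k$. Starting with $F=\emptyset$ and repeating this $2b'+h+1$ times gives a contradiction.

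**Increasing the potential.** Fix a drawing of $F$. Start with $E=F$, and add one or two curves of $E_0$ at a time for as long as this increases $\varphi$. In the end $|E|=O(1)$. Each curve of $E_0\setminus E$ splits a boundary circle of $\Lambda(E)$, and no two of them alternate. Thus the bands of these curves form a planar system along each circle, and adding them one by one always splits a circle. In particular, $\varphi(E)=\varphi(F\cup E_0)\ge\Phi(F)$.

Remove the links of $F$ from the members of $\mathcal I$, add the vertices at their ends to $Z$, and remove their ports from $S$. This gives a task with $O(1)$ members, since a port occurs in only one event that holds. Order its slots cyclically by traversing the boundary circles of $\Lambda(E)$ one after another. Every interval of this order is formed by $O(1)$ boundary arcs of hubs. So (4) gives the bound $d=O(1)$ required in Lemma 10.

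Let $\mathcal A$ consist of the chords that have both ports on one boundary circle of $\Lambda(E)$ and alternate with no curve of $E_0\setminus E$. Apply Lemma 10.

Suppose that outcome (a) occurs. After the bands of $E_0\setminus E$ are added, each chord of the plan still has both ends on one circle, and no two of these chords alternate. So they can be drawn disjointly in a thin collar outside $\Lambda(F\cup E_0)$. Each of the curves starts into $D_P$ at a port, and its interior avoids $\partial D_P$. Hence it stays in $D_P$. Together with the drawing of $F$, this gives a drawable plan for $(\mathcal I,Z,S)$, contrary to our assumption.

So (b) or (c) occurs, and we obtain one of the following:

- a link whose ports lie on different boundary circles of $\Lambda(E)$;
- a link whose ports alternate with the ends of a curve of $E_0\setminus E$;
- two links whose ports alternate on one circle.

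Consider any drawing of $F$ together with these new links in which the bands of $F$ are twisted as in the fixed drawing. In all three cases, its union with $E_0$ has $\varphi>\varphi(E)\ge\Phi(F)$.

Carry out this construction once for each of the at most $2^{|F|}$ patterns of twists that occur in drawings of $F$. Let $F'$ consist of $F$ and all the links obtained. Every drawing of $F'$ restricts to a drawing of $F$ with one of these patterns. Hence $\Phi(F')>\Phi(F)$. ∎

*Proof of Lemma 4.* By Section 4.2 and Lemma 6, it suffices to show that the initial task has a drawable plan. Suppose that it does not.

Form the multigraph whose vertices are the pieces, with an edge for each cycle of $\mathcal C$ that borders two different pieces. By (3), deleting $O(1)$ edges leaves a disjoint union of paths and cycles. So the pieces can be listed as $P_1,\dots,P_N$ in such a way that only $O(1)$ edges leave any block of consecutive pieces. Note that $N=O(n)$.

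A vertex incident with slots of two different pieces lies on a cycle that borders both, and every cycle has at most $\rho$ vertices of $\Gamma$. Hence, for every block, only $O(1)$ vertices are incident with slots both inside and outside the block. Call them its *border vertices*.

We maintain a task without a drawable plan whose slots are those of a block, and whose members end in $Z_1$ or at border vertices of the block. Such a task has $O(1)$ members. The initial task is of this kind.

Split the task along the two halves of its block. This adds $O(1)$ facts. There are no bridges, because the ports of a link lie in one component of $D$. Drawable plans of the two new tasks would use different components of $D$, so by Lemma 8 they would combine to a drawable plan. Hence one of the new tasks has no drawable plan.

Consider a vertex outside $Z_1$ at an end of a member of this new task. It is incident with a slot inside the new block, by confinement. It is also incident with a slot outside the new block, because it was a border vertex before or is incident with both halves. So the invariant is preserved.

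After $O(\log n)$ splits the block is a single piece, which contradicts Lemma 11.

The whole argument adds $O(\log n)$ facts in this search and in each of $O(1)$ applications of Lemmas 9 and 10. All constants depend only on $k$, so $c$ can be chosen as announced in Section 3. ∎

This completes the proof of Theorem 1.

## 5 Monotone circuits

We now state the second theorem formally.

**Theorem 2.** *Fix $k\ge1$, a graph $H$, and a minor-closed class $\mathcal G$. Each of the following properties of graphs on the vertex set $\{1,\dots,n\}$ has monotone circuits of size $n^{O(\log n)}$:*

(a) *containing $k$ vertex-disjoint paths, or $k$ edge-disjoint paths, between prescribed pairs of terminals;*

(b) *containing $H$ as a topological minor, as a minor, or as an immersion;*

(c) *not belonging to $\mathcal G$.*

*Proof.* We begin with vertex-disjoint paths. Let $w=\lceil c\log n\rceil$ and fix a template. A *candidate* is a set of at most $w$ facts that satisfies conditions 1 and 2 in the definition of a position. These conditions do not depend on the edges of the input. The number $M$ of candidates is $n^{O(w)}$.

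For a candidate $\alpha$, let $g_{\alpha,0}$ be the conjunction of the edge variables required by condition 3. For $0\le r<M$, put

$$g_{\alpha,r+1}=g_{\alpha,r}\wedge\bigwedge_{f\in\alpha}g_{\alpha\setminus\{f\},r}\wedge\bigwedge_{a\in V(A)}\ \bigvee_{v\in V}g_{\alpha\cup\{(a,v)\},r}\wedge\bigwedge_{v\in V}\ \bigvee_{a\in V(A)\cup\{\bot\}}g_{\alpha\cup\{(a,v)\},r}.$$

Gates indexed by noncandidates are 0, and the last two conjunctions are omitted when $|\alpha|=w$.

The families $\{\alpha: g_{\alpha,r}=1\}$ decrease with $r$, so they have stabilized at $r=M$. Each of them contains every $w$-strategy, and the last one is a $w$-strategy if it is nonempty. Thus $g_{\emptyset,M}=1$ if and only if the template has a $w$-strategy. Take the disjunction over the at most $n^k$ templates. By Theorem 1, this circuit decides whether there is a linkage. Its size is $n^{O(\log n)}$.

For edge-disjoint paths, construct a graph with $k$ copies of every vertex and one vertex $x_{uv}$ for every pair $uv$. Join $x_{uv}$ to all copies of $u$ and $v$ if $uv$ is an edge of the input. The required edge-disjoint paths exist if and only if there are vertex-disjoint paths joining the $i$-th copy of $s_i$ to the $i$-th copy of $t_i$, for all $i$. The new graph has $O(n^2)$ vertices, and each of its edge variables is an input variable or 0. This construction also allows different pairs to share terminals. An immersion of $H$ consists of an injective placement of $V(H)$ and edge-disjoint paths for the edges of $H$. So a disjunction over all placements handles immersions.

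For topological minors, again take a disjunction over all injective placements of $V(H)$. Replace the image of each vertex of $H$ by one copy for each incident edge of $H$. Every copy inherits the neighbors outside the image of $V(H)$. The two copies belonging to an edge of $H$ are adjacent if their originals are. The placement extends to a subdivision of $H$ exactly when these $|E(H)|$ pairs of copies have a linkage.

A graph contains $H$ as a minor if and only if it contains one of finitely many graphs, depending on $H$, as a topological minor. To see this, suppress the vertices of degree two inside the branch sets of a minimal model. Finally, $\mathcal G$ is characterized by finitely many excluded minors [23]. Both remaining cases are therefore finite disjunctions of the previous one. ∎

## 6 Discussion

We have shown that negation saves at most a quasi-polynomial factor for disjoint paths and for all minor-closed properties. Structure theory enters only in the analysis. The circuits themselves are the same consistency test for every $k$.

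The logarithm comes entirely from the embedded parts of the decomposition. When these are absent, the same circuits have polynomial size.

**Proposition 5.** *If a minor-closed class $\mathcal G$ excludes a planar graph, then its complement has monotone circuits of polynomial size.*

*Proof.* Consider a graph of bounded treewidth with $k$ pairs of terminals. Add the terminals to all bags of a tree decomposition of bounded width, and regard each whole bag as the apex set of its torso. In the proof of Lemma 4, the family $\mathcal L$ is then empty, and only $O(1)$ facts are used. So the induction of Section 4.1, with $V'=V$, proves Theorem 1 for such graphs with a constant $w$.

The graphs in $\mathcal G$ have bounded treewidth [19]. So do the graphs obtained from them by copying a bounded number of vertices, as in the proof of Theorem 2. Hence the circuit of Theorem 2(c) with a suitable constant $w$ rejects all graphs in $\mathcal G$. It accepts all other graphs, because a linkage gives a $w$-strategy for every $w$. ∎

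We prove no lower bounds in this paper, and several questions about upper bounds remain.

The constant in our exponent depends on $k$ through the structure theorem and the irrelevant vertex theorem. Are there monotone circuits of size $f(k)\cdot n^{O(\log n)}$ with an absolute constant in the exponent?

Our circuits are deep, since they iterate up to a fixed point. It would be interesting to determine the monotone depth of the same problems.

Finally, Lemma 2 relies on the move that fills a vertex. Does Theorem 1 hold for the existential pebble game of [13], in which only labels can be placed?
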